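\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{The spaces $\ell_1$ and $L_1$ are not determined by their
uniform structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Two statements are established:
\begin{itemize}
\item There is a Banach space which is uniformly homeomorphic to
$\ell_1$ and fails the Radon--Nikod\'ym property. In particular, it is
not isomorphic to a subspace of $\ell_1$.

\item There is a Banach space which is uniformly homeomorphic to $L_1$
and is not complemented in its bidual. In particular, it is not
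isomorphic to $L_1$.
\end{itemize}

The first statement settles the case $p=1$ left open by
Johnson--Lindenstrauss--Schechtman (1996), who showed that $\ell_p$
is determined by its uniform structure for $1<p<\infty$.\medskip

Both proofs rest on a lifting theorem: an operator on $L_1$ has a
uniformly continuous lifting through a quotient map $\ell_1\to L_1$ if
and only if it is a Dunford--Pettis operator. The lifting is written with
the dyadic weights used by Baudier--Lancien (2008) and
Ostrovskii (2012) to embed locally finite metric spaces.

\section{Introduction}

We begin with the terminology. Banach spaces are real, and operators
are bounded and linear. By $L_1$ we mean $L_1(\Omega,\mu)$, where
$\mu$ is an atomless probability measure on a countably generated
$\sigma$-algebra. Every such space is isometric to $L_1(0,1)$.

\begin{definition}
Two Banach spaces are {\it uniformly homeomorphic} if there is a
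bijection between them which is uniformly continuous together with its
inverse. A Banach space $X$ is {\it determined by its uniform
structure} if every Banach space uniformly homeomorphic to $X$ is
isomorphic to $X$.\smallskip

A {\it gauge} is a non-decreasing function
$\omega:(0,\infty)\to(0,\infty)$ such that
\[
\omega(t)\ge t\ \hbox{ for all }t,\qquad \lim_{t\to0}\omega(t)=0,
\qquad \lim_{t\to0}\frac{\omega(t)}t=\infty.
\]
An example is $\omega(t)=t+\sqrt t$. A map $F$ between Banach spaces
is {\it $\omega$-continuous} if there is $C<\infty$ such that
$\|F(a)-F(b)\|\le C\omega(\|a-b\|)$ for all $a\ne b$. Such a map is
uniformly continuous.\smallskip

An operator $T$ on $L_1$ is a {\it Dunford--Pettis operator} if the
set $\{Th:~|h|\le1\}$ is relatively compact in norm.\smallskip

A Banach space has the {\it Radon--Nikod\'ym property} (RNP) if every
uniformly bounded martingale with values in it converges almost
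everywhere. This property passes to closed subspaces and to isomorphic
copies, and $\ell_1$ has it; see \cite{DU77}.
\end{definition}

The spaces $\ell_p$, $1<p<\infty$, are determined by their uniform
structure \cite{JLS96}. Whether the same is true of $\ell_1$ is a
well-known problem (see \cite{JLS96,BL00,GLZ14}), and we know of no
earlier solution. The answer is negative, both for $\ell_1$ and for
$L_1$:

\begin{theorem}\label{T:ell1}
There is a closed subspace $Y$ of $L_1$ which fails the RNP and is
uniformly homeomorphic to $\ell_1$. Moreover, for every gauge $\omega$
there is a bijection $\Phi:Y\to\ell_1$ such that $\Phi$ and
$\Phi^{-1}$ are $\omega$-continuous.
\end{theorem}

\begin{theorem}\label{T:L1}
Every Banach space containing a complemented copy of $\ell_1$ is
uniformly homeomorphic to a Banach space which is not complemented in
its bidual. Consequently, $L_1$ is not determined by its uniform
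structure.
\end{theorem}

We derive them from part (a) of the next theorem. Part (b) shows that
its hypothesis cannot be weakened.

\begin{theorem}\label{T:lift}
Let $Q:\ell_1\to L_1$ be a surjective operator and let $T$ be an
operator on $L_1$.
\begin{itemize}
\item[{\rm(a)}] If $T$ is a Dunford--Pettis operator, then for every
gauge $\omega$ there is an $\omega$-continuous map
$\tau:L_1\to\ell_1$ with $Q\circ\tau=T$.

\item[{\rm(b)}] If there is a uniformly continuous map
$\tau:L_1\to\ell_1$ with $Q\circ\tau=T$, then $T$ is a
Dunford--Pettis operator.
\end{itemize}
\end{theorem}

\begin{remark}
We record some consequences and one limitation.
\begin{itemize}
\item[(a)] A uniform homeomorphism of Banach spaces is bilipschitz for
large distances. Hence $\ell_1$ and $L_1$ are not determined by their
coarse structure either.

\item[(b)] Suppose that $X$ contains a complemented copy of $\ell_1$,
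and that $X$ either has the RNP or is complemented in its bidual. Then
$X$ is not determined by its uniform structure. In the first case we
replace the copy of $\ell_1$ by $Y$, and in the second we apply
Theorem \ref{T:L1}.

\item[(c)] The space $Y$ has no bilipschitz embedding into $\ell_1$.
Indeed, a separable Banach space which admits a bilipschitz embedding
into a space with the RNP is isomorphic to a subspace of that space
(see \cite[\S1]{Ben85}). So the condition $\omega(t)/t\to\infty$
cannot be dropped in Theorem \ref{T:ell1}, and we do not decide
whether $\ell_1$ is determined by its Lipschitz structure.
\end{itemize}
\end{remark}

The argument combines (a) a splitting of functions into dyadic layers,
written with the weights from \cite{BL08,Ost12}; (b) the passage from a nonlinear
lifting to a homeomorphism, which goes back to \cite{AL78}; (c) a way
of attaching a Banach space to an operator on $L_1$ which follows
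\cite{JL80,Bou81}. Section \ref{S:previous} has the details.

\section{Proof in the case of $\ell_1$}\label{S:ell1}

Fix an increasing sequence of finite partitions of $\Omega$ which
generates the $\sigma$-algebra, and let $E_0,E_1,\dots$ be the
corresponding conditional expectations. They are projections of norm
one, $E_{i+1}E_i=E_i$, and $E_if\to f$ for each $f\in L_1$. The
convergence is therefore uniform on compact sets. Each of these
properties is inherited by subsequences.

\begin{observation}\label{O:local}
Let $q:Z\to L_1$ be a surjective operator defined on a Banach space
$Z$. There are $M<\infty$ and operators $u_i:E_i(L_1)\to Z$ such that
$\|u_i\|\le M$ and $qu_if=f$ for all $f\in E_i(L_1)$.
\end{observation}

Indeed, by the open mapping theorem there is $M$ such that each unit
vector of $L_1$ has a preimage of norm at most $M$. The normalized
indicators of the non-null atoms of the $i$th partition form a basis
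of $E_i(L_1)$ which is isometrically equivalent to the unit vector
basis of some $\ell_1^d$. We send each of them to such a preimage.

\subsection{Pasting of local liftings}

For $r\ge0$ we define weights $\lambda_i(r)$, $i\ge0$. If $r\le1$, let
$\lambda_0(r)=1$. If $2^{i-1}\le r\le2^i$ with $i\ge1$, let
\[
\lambda_{i-1}(r)=\frac{2^i-r}{2^{i-1}},\qquad
\lambda_i(r)=\frac{r-2^{i-1}}{2^{i-1}}.
\]
All remaining weights are zero. The functions $\lambda_i$ are
continuous and non-negative, their sum is $1$, and $\lambda_i(r)=0$
for $r\ge2^{i+1}$.

In \cite{BL08,Ost12} embeddings $s_i$ of larger and larger balls are
pasted by a formula of the form
$a\mapsto\sum_i\lambda_i(\|a\|)s_i(a)$. This works because the balls
are finite. In our situation compactness replaces finiteness, but it
is available only for the images of the sets $\{|h|\le 2^i\}$. We
therefore evaluate the weights at the function $|f|$ instead of the
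number $\|f\|$. For $f\in L_1$ let
\[
f_i=\lambda_i(|f|)\,f,\qquad f^{[i]}=f_0+\dots+f_i .
\]

\begin{lemma}\label{L:layers}
For $f,g\in L_1$ we have $|f^{[i]}|\le2^{i+1}$ and
$\sum_i\|f_i\|=\|f\|$. Also $f^{[i]}\to f$ in $L_1$, and
\begin{equation}\label{E:layers}
\sum_{i=0}^\infty\|f_i-g_i\|\le5\|f-g\|.
\end{equation}
\end{lemma}

\begin{proof}
We have $|f^{[i]}|\le|f|$, and $f^{[i]}$ vanishes where
$|f|\ge2^{i+1}$. This gives the first assertion. The next two follow
from $\sum_i\lambda_i=1$.

To prove \eqref{E:layers}, consider the odd, piecewise smooth,
continuous functions $\theta_i(t)=\lambda_i(|t|)t$. On $(0,1)$ only
$\theta_0$ is nonzero, and $\theta_0'=1$. On $(a,2a)$, where
$a=2^{i-1}$ and $i\ge1$, only $\theta_{i-1}$ and $\theta_i$ are
nonzero, and
\[
\theta_{i-1}'(t)=\frac{2a-2t}a\in[-2,0],\qquad
\theta_i'(t)=\frac{2t-a}a\in[1,3].
\]
Thus $\sum_i|\theta_i'|\le5$ almost everywhere, and so
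$\sum_i|\theta_i(t)-\theta_i(t')|\le5|t-t'|$ for all real $t,t'$. It
remains to substitute $f$ and $g$ and to integrate over $\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:lift}{\rm(a)}]
Choose positive numbers $\delta_i$, $i\ge0$, such that
$\delta_{i+1}\le\delta_i/2$ and $\omega(t)\ge(i+1)t$ for
$0<t\le\delta_i$. Given $t>0$, let $k$ be the number of indices $i$
with $\delta_i\ge t$. Then $kt\le\omega(t)$ and $\delta_k<t$, so
\begin{equation}\label{E:gauge}
\sum_{i=0}^\infty\min\{t,\delta_i\}\le kt+2\delta_k\le3\omega(t).
\end{equation}

Each of the sets $\{Th:~|h|\le2^{i+2}\}$ is relatively compact.
Passing to a subsequence of $\{E_i\}$, and keeping the notation, we
may assume that
\begin{equation}\label{E:approx}
\|Th-E_iTh\|\le\delta_i\qquad\hbox{whenever }|h|\le2^{i+2}.
\end{equation}
Let $M$ and $u_i$ be given by Observation \ref{O:local} for $q=Q$.
\medskip

\noindent{\bf Step 1: an approximate lifting.} The operators
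$s_i=u_iE_iT$ satisfy $\|s_i\|\le M\|T\|$ and $Qs_i=E_iT$. We paste
them by letting
\[
\varphi(f)=\sum_{i=0}^\infty s_i(f_i).
\]
By Lemma \ref{L:layers} the series converges absolutely, and
\begin{equation}\label{E:phi}
\|\varphi(f)-\varphi(g)\|\le5M\|T\|\,\|f-g\|.
\end{equation}

\noindent{\bf Step 2: a correction.} Let
$d_i=u_{i+1}(E_{i+1}-E_i)T$. Then $\|d_i\|\le2M\|T\|$. Since
$E_{i+1}-E_i=E_{i+1}(I-E_i)$, inequality \eqref{E:approx} gives
$\|d_ih\|\le M\delta_i$ whenever $|h|\le2^{i+2}$. Hence the series
\[
\psi(f)=\sum_{i=0}^\infty d_i(f^{[i]})
\]
converges absolutely.

Let $t=\|f-g\|>0$. By Lemma \ref{L:layers}, the function
$h=f^{[i]}-g^{[i]}$ satisfies both $|h|\le2^{i+2}$ and $\|h\|\le5t$.
Using \eqref{E:gauge} we obtain
\begin{equation}\label{E:psi}
\begin{split}
\|\psi(f)-\psi(g)\|&\le
M\sum_{i=0}^\infty\min\{10\|T\|t,\delta_i\}\\
&\le3M\max\{1,10\|T\|\}\,\omega(t).
\end{split}
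\end{equation}

\noindent{\bf Step 3: the exact lifting.} By \eqref{E:phi} and
\eqref{E:psi}, the map $\tau=\varphi+\psi$ is $\omega$-continuous.
Summation by parts gives
\[
\begin{split}
Q\Big(\sum_{i=0}^ns_i(f_i)+\sum_{i=0}^{n-1}d_i(f^{[i]})\Big)
&=\sum_{i=0}^nE_iTf_i+\sum_{i=0}^{n-1}(E_{i+1}-E_i)Tf^{[i]}\\
&=E_nTf^{[n]}.
\end{split}
\]
As $n\to\infty$, the left-hand side tends to $Q\tau(f)$ and the
right-hand side tends to $Tf$.
\end{proof}

\subsection{The spaces $Y_T$}

Until the end of section \ref{S:L1} we fix a surjective operator
$Q:\ell_1\to L_1$ with $\|Q\|\le1$. It exists because $L_1$ is
separable. For an operator $T$ on $L_1$ let
\[
Y_T=\{(x,y)\in L_1\oplus\ell_1:~Qy=x-Tx\},\qquad
\|(x,y)\|=\|x\|+\|y\|.
\]
This is a closed subspace of the $\ell_1$-sum of $L_1$ and $\ell_1$.
In particular, it is isometric to a subspace of $L_1$.

\begin{lemma}\label{L:homeo}
If $T$ is a Dunford--Pettis operator and $\omega$ is a gauge, then
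there is a bijection $\Phi:Y_T\to\ell_1$ such that $\Phi$ and
$\Phi^{-1}$ are $\omega$-continuous.
\end{lemma}

\begin{proof}
Take $\tau$ from Theorem \ref{T:lift}(a) and define
\[
\Phi(x,y)=y+\tau(x),\qquad \Psi(w)=\big(Qw,\ w-\tau(Qw)\big).
\]
For $w\in\ell_1$ we have $Q(w-\tau(Qw))=Qw-TQw$, so $\Psi(w)\in Y_T$.
Also $\Phi(\Psi(w))=w$. For $(x,y)\in Y_T$ we have
\[
Q\Phi(x,y)=(x-Tx)+Tx=x,
\]
and hence $\Psi(\Phi(x,y))=(x,y)$. Both maps are $\omega$-continuous,
because $\omega$ is non-decreasing, $\omega(t)\ge t$, and
$\|Q\|\le1$.
\end{proof}

The space $Y_T$ does not depend on $\omega$. It remains to choose $T$
so that $Y_T$ differs from $\ell_1$ in its linear structure.

\subsection{A semigroup of Dunford--Pettis operators}

Let $G=\{-1,1\}^{\mathbb N}$ be the Cantor group with its Haar
probability measure $m$. Denote the coordinate functions by
$r_1,r_2,\dots$ and the Walsh functions by $w_A=\prod_{n\in A}r_n$,
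where $A\subset\mathbb N$ is finite. Put
\[
\rho_n=(n+1)^{-1/2},\qquad \rho_A=\prod_{n\in A}\rho_n.
\]
For $t>0$ let $P_t$ be the operator of convolution with the product
probability measure on $G$ under which $r_n$ has mean $\rho_n^t$. It
is a contraction on $L_1(G)$ and on $L_2(G)$, and
$P_tw_A=\rho_A^tw_A$. It follows that $P_tP_s=P_{t+s}$.

\begin{lemma}\label{L:semigroup}
{\rm(i)} Each $P_t$ is a Dunford--Pettis operator on $L_1(G)$.

{\rm(ii)} The operator $P_1$ on $L_1(G)$ does not factor through a
Banach space with the RNP.
\end{lemma}

\begin{proof}
(i) For nonempty $A$ we have $\rho_A\le\rho_{\max A}$. Hence for each
$\varepsilon>0$ only finitely many of the eigenvalues $\rho_A^t$
exceed $\varepsilon$. So $P_t$ is compact on $L_2(G)$, and
$\{P_th:~|h|\le1\}$ is relatively compact in $L_1(G)$.\smallskip

(ii) For $\gamma=(\gamma_j)\in G$ let
\[
k_n(\gamma)=\prod_{j=1}^n(1+\gamma_jr_j),\qquad
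b_n(\gamma)=P_1k_n(\gamma)=\prod_{j=1}^n(1+\rho_j\gamma_jr_j).
\]
These are non-negative elements of $L_1(G)$ of norm one. As functions
of $\gamma$, the $k_n$ form an $L_1(G)$-valued martingale on $(G,m)$.
Since $\sum_j\rho_j^2=\infty$, we have
\[
\int_G b_n(\gamma)^{1/2}\,dm
=\prod_{j=1}^n\frac{\sqrt{1+\rho_j}+\sqrt{1-\rho_j}}2
\le\prod_{j=1}^n\Big(1-\frac{\rho_j^2}8\Big)\longrightarrow0.
\]
Thus for every $\gamma$ the unit vectors $b_n(\gamma)$ tend to zero in
measure, and so they do not converge in $L_1(G)$.

Suppose that $P_1=VU$, where $U:L_1(G)\to Z$ and $V:Z\to L_1(G)$ are
operators and $Z$ has the RNP. Then $Uk_n$ is a uniformly bounded
martingale in $Z$. Hence $b_n(\gamma)=VUk_n(\gamma)$ converges for
almost every $\gamma$, a contradiction.
\end{proof}

\subsection{Completion of the proof}\label{S:completion}

Take $\Omega=G\times\{0,1,2,\dots\}$, and let $\mu$ be equal to
$2^{-k-1}m$ on $G\times\{k\}$. We identify $h\in L_1$ with the
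sequence $(x_0,x_1,\dots)$, where $x_k=2^{-k-1}h(\cdot,k)$. Then $L_1$
becomes the $\ell_1$-sum of countably many copies of $L_1(G)$, and the
condition $|h|\le1$ becomes $|x_k|\le2^{-k-1}$ for all $k$. Let
\[
B_k=P_{2^{-k}},\qquad\hbox{so that}\qquad B_0=P_1
\quad\hbox{and}\quad B_{k+1}^2=B_k.
\]
We shall use two weighted shifts on $L_1$:
\begin{align*}
T_1(x_0,x_1,x_2,\dots)&=(2B_1x_1,\ 2B_2x_2,\ 2B_3x_3,\dots),\\
T_2(x_0,x_1,x_2,\dots)&=(0,\ B_1x_0,\ B_2x_1,\dots).
\end{align*}

Both are Dunford--Pettis operators. Indeed, suppose that
$|x_k|\le2^{-k-1}$ for all $k$. By Lemma \ref{L:semigroup}(i), the
contribution of $x_k$ to the image lies in a fixed compact subset of
the ball of radius $2^{-k}$. A sum of compact sets with summable radii
is compact.

\begin{proof}[Proof of Theorem \ref{T:ell1}]
Let $Y=Y_{T_1}$. In view of Lemma \ref{L:homeo}, we only have to show
that $Y$ fails the RNP. Define an operator $R:L_1(G)\to L_1$ by
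\[
Rg=(2^{-k}B_kg)_{k=0}^\infty.
\]
The $k$th coordinate of $T_1Rg$ is
$2B_{k+1}(2^{-k-1}B_{k+1}g)=2^{-k}B_kg$. So $T_1R=R$, and
$Ug=(Rg,0)$ defines an operator from $L_1(G)$ into $Y$.

Define $V:Y\to L_1(G)$ by $V(x,y)=x_0$. Then $VU=B_0=P_1$. By Lemma
\ref{L:semigroup}(ii), the space $Y$ fails the RNP.
\end{proof}

\section{Proof in the case of $L_1$}\label{S:L1}

The space $L_1$ itself fails the RNP, so a different invariant is
needed. We use the shift $T_2$ and the following lifting principle of
Lindenstrauss \cite{Lin64}, whose standard proof we include.

\begin{lemma}\label{L:Lind}
Let $q:Z\to L_1$ be a surjective operator defined on a Banach space
$Z$. If $N=\ker q$ is complemented in its bidual, then there is an
operator $S:L_1\to Z$ with $qS=I$.
\end{lemma}

\begin{proof}
Let $M$ and $u_i$ be as in Observation \ref{O:local}. For $f\in L_1$
let $\widetilde Sf\in Z^{**}$ be the weak$^*$ limit of $u_iE_if$ along
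a fixed free ultrafilter. Then $\widetilde S$ is an operator and
$q^{**}\widetilde Sf=f$.

Since $q$ is surjective, $\ker q^{**}=N^{\perp\perp}$, which we
identify with $N^{**}$. Let $\Pi:N^{**}\to N$ be a bounded projection.
Given $f$, pick $z\in Z$ with $qz=f$ and put
\[
Sf=z+\Pi(\widetilde Sf-z).
\]
As $\Pi$ is the identity on $N$, this does not depend on the choice of
$z$. Hence $S$ is linear. It is bounded because $z$ can be chosen with
$\|z\|\le M\|f\|$, and $qSf=qz=f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:L1}]
We show first that $Y_{T_2}$ is not complemented in its bidual. It is
the kernel of the surjective operator
\[
q:L_1\oplus\ell_1\to L_1,\qquad q(x,y)=Qy-(I-T_2)x.
\]
If it were complemented in its bidual, Lemma \ref{L:Lind} would give
operators $S_1:L_1\to L_1$ and $S_2:L_1\to\ell_1$ such that
\begin{equation}\label{E:split}
QS_2-(I-T_2)S_1=I.
\end{equation}

Define $\Lambda:L_1\to L_1(G)$ by $\Lambda x=\sum_{k\ge0}B_kx_k$. Then
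\[
\Lambda T_2x=\sum_{k\ge0}B_{k+1}^2x_k=\Lambda x,
\]
that is, $\Lambda(I-T_2)=0$. Applying $\Lambda$ to \eqref{E:split} we
get $\Lambda=\Lambda QS_2$, so $\Lambda$ factors through $\ell_1$. But
$\Lambda(g,0,0,\dots)=P_1g$. Hence $P_1$ factors through $\ell_1$,
contrary to Lemma \ref{L:semigroup}(ii).\smallskip

Now let $X$ be isomorphic to $X_0\oplus\ell_1$. By Lemma
\ref{L:homeo}, $X$ is uniformly homeomorphic to $X_0\oplus Y_{T_2}$.
The latter space is not complemented in its bidual, because being
complemented in the bidual passes to complemented subspaces. Finally,
$L_1$ contains a complemented copy of $\ell_1$ and is complemented in
its bidual, which gives the last assertion.
\end{proof}

\section{Proof of the converse part of the lifting theorem}

We adapt the midpoint argument by which Enflo showed that $L_1$ and
$\ell_1$ are not uniformly homeomorphic (see \cite{Ben85}).

\begin{proof}[Proof of Theorem \ref{T:lift}{\rm(b)}]
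For a measurable set $B$, let $\alpha(B)$ be the infimum of those
$r>0$ for which $\{Th:~0\le h\le{\bf1}_B\}$ lies within distance $r$
of a compact set. We have to show that $\alpha(\Omega)=0$.

The function $\alpha$ is finitely subadditive on disjoint sets, and
$\alpha(B)\le\|T\|\mu(B)$. Hence it is countably subadditive on
disjoint sets. It suffices to prove that for each $\varepsilon>0$,
every set $A$ of positive measure contains a set $B$ of positive
measure with
\begin{equation}\label{E:alpha}
\alpha(B)\le2\varepsilon\|Q\|\mu(B).
\end{equation}
Indeed, a maximal disjoint family of such sets $B$ then covers
$\Omega$ up to a null set, and so $\alpha(\Omega)\le2\varepsilon\|Q\|$.

Fix $A$ and $\varepsilon$. For $r>0$ put
\[
\kappa(r)=\sup\left\{
\frac{\|\tau(x+c{\bf1}_B)-\tau(x)\|}{c\mu(B)}:~
x\in L_1,\ B\subset A,\ c\mu(B)\ge r\right\}.
\]
This number is finite, since a uniformly continuous map on a Banach
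space is Lipschitz for large distances. The function $\kappa$ is
non-increasing; let $\kappa_\infty$ be its limit at infinity. Choose
$r$ with $\kappa(r)\le\kappa_\infty+\varepsilon$. Then choose $x$, $c$
and $B\subset A$ with $d:=c\mu(B)\ge2r$ such that the points
$a=\tau(x)$ and $b=\tau(x+c{\bf1}_B)$ satisfy
$\|a-b\|\ge(\kappa_\infty-\varepsilon)d$.

Let $K\subset\ell_1$ consist of the sequences lying coordinatewise
between $a$ and $b$. This set is compact and convex, and for every
$v\in\ell_1$
\[
\|v-a\|+\|v-b\|=\|a-b\|+2\dist(v,K).
\]
Take $B'\subset B$ with $\mu(B')=\mu(B)/2$, and let
$v=\tau(x+c{\bf1}_{B'})$. Both $\|v-a\|$ and $\|v-b\|$ are at most
$(\kappa_\infty+\varepsilon)d/2$, so $\dist(v,K)\le\varepsilon d$. We
apply $Q$ and use $Qv=Tx+cT{\bf1}_{B'}$. For $h={\bf1}_{B'}$ this
gives
\begin{equation}\label{E:near}
\dist(Th,K')\le\varepsilon\|Q\|\mu(B),\qquad\hbox{where }
K'=c^{-1}(QK-Tx).
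\end{equation}

The set of all $h$ satisfying \eqref{E:near} is closed and convex,
hence weakly closed. Since $\mu$ is atomless, every $h$ with
$0\le h\le{\bf1}_B$ and $\int h\,d\mu=\mu(B)/2$ is a weak limit of
indicators ${\bf1}_{B'}$ as above. So \eqref{E:near} holds for every
such $h$.

Finally, let $0\le h\le{\bf1}_B$ be arbitrary, and write
$\int h\,d\mu=\beta\mu(B)$. Inequality \eqref{E:near} applies to
$\frac12(h+(1-\beta){\bf1}_B)$. Therefore $Th$ lies within distance
$2\varepsilon\|Q\|\mu(B)$ of the compact set
$2K'-\{sT{\bf1}_B:~0\le s\le1\}$. This proves \eqref{E:alpha}.
\end{proof}

\section{Relations with previous results}\label{S:previous}

The closest earlier result points in the opposite direction.

\begin{theorem}[\cite{JLS96}]
If $1<p<\infty$, then every Banach space uniformly homeomorphic to
$\ell_p$ is isomorphic to $\ell_p$.
\end{theorem}

By Theorem \ref{T:ell1}, the range of $p$ cannot be extended to $p=1$.
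For that value it was known that a space uniformly homeomorphic to
$\ell_1$ is an $\mathcal L_1$-space \cite{HM82}, and that $L_1$ is not
uniformly homeomorphic to $\ell_1$ (Enflo, see \cite{Ben85}). The
second fact corresponds to the case $T=I$ of Theorem \ref{T:lift}(b).
\medskip

The first uniformly homeomorphic non-isomorphic Banach spaces were
found by Aharoni and Lindenstrauss \cite{AL78}, and the first
separable ones by Ribe \cite{Rib84}. Kalton \cite{Kal04,Kal12,Kal13}
constructed many more. Separable Lipschitz equivalent non-isomorphic
spaces appear in the recent preprint \cite{OAI26}.

The examples of \cite{AL78}, and many of Kalton's, come from a
nonlinear right inverse of a quotient map. Lemma \ref{L:homeo} uses
the same triangular change of variables. The difference is that our
map $Q$ has no uniformly continuous right inverse. We lift the
operator $T$ instead of the identity, and compensate by using the
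space $Y_T$.\medskip

Spaces of the type $Y_T$ come from the linear theory. Johnson and
Lindenstrauss \cite{JL80} and Bourgain \cite{Bou81} built
$\mathcal L_1$-spaces with unusual properties out of quotient maps
onto $L_1$ and operators on $L_1$. Subspaces of $L_1$ which have the
Schur property and fail the RNP were first constructed by Bourgain and
Rosenthal \cite{BR80}.

Our space $Y$ is such a subspace. Indeed, let $(x_n,y_n)$ be weakly
null in $Y$. Then $\|y_n\|\to0$. The sequence $(x_n)$ is uniformly
integrable, so $(T_1x_n)$ is relatively compact and weakly null. Hence
$x_n=Qy_n+T_1x_n$ tends to zero in norm.

Lemma \ref{L:semigroup} is classical in substance. It is the
singularity of a Riesz product, together with the well-known use of
singular measures with vanishing Fourier coefficients to produce
Dunford--Pettis operators which are not representable (see
\cite{DU77}).\medskip

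The weights $\lambda_i$ are those of Baudier and Lancien \cite{BL08}.
Ostrovskii \cite{Ost12} used them to prove the following
local-to-global principle.

\begin{theorem}[\cite{Ost12}]
If the finite subsets of a locally finite metric space embed into a
Banach space $X$ with uniformly bounded distortion, then the whole
space has a bilipschitz embedding into $X$.
\end{theorem}

Theorem \ref{T:lift}(a) is a principle of the same kind for liftings.
The sets $\{|h|\le2^i\}$ play the role of the finite balls, and the
finite rank operators $s_i$ play the role of the local embeddings. In
\cite{Ost12} a selection of subsequences prevents cancellation between
consecutive pieces. Here no lower estimate for the pasted map is
needed, since Lemma \ref{L:homeo} gives a formula for the inverse of
$\Phi$.

\begin{small}
\begin{thebibliography}{OAI26}

\bibitem[AL78]{AL78} I.~Aharoni, J.~Lindenstrauss, Uniform equivalence
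between Banach spaces, {\it Bull. Amer. Math. Soc.} {\bf84} (1978),
281--283.

\bibitem[BL08]{BL08} F.~Baudier, G.~Lancien, Embeddings of locally
finite metric spaces into Banach spaces, {\it Proc. Amer. Math. Soc.}
{\bf136} (2008), 1029--1033.

\bibitem[Ben85]{Ben85} Y.~Benyamini, The uniform classification of
Banach spaces, in: {\it Texas Functional Analysis Seminar 1984--1985},
Longhorn Notes, Univ. Texas Press, Austin, 1985, 15--38;
arXiv:math/9406215.

\bibitem[BL00]{BL00} Y.~Benyamini, J.~Lindenstrauss, {\it Geometric
Nonlinear Functional Analysis}, Vol.~1, Amer. Math. Soc., Providence,
2000.

\bibitem[Bou81]{Bou81} J.~Bourgain, A new class of
$\mathcal L^1$-spaces, {\it Israel J. Math.} {\bf39} (1981), 113--126.

\bibitem[BR80]{BR80} J.~Bourgain, H.\,P.~Rosenthal, Martingales valued
in certain subspaces of $L^1$, {\it Israel J. Math.} {\bf37} (1980),
54--75.

\bibitem[DU77]{DU77} J.~Diestel, J.\,J.~Uhl, {\it Vector Measures},
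Amer. Math. Soc., Providence, 1977.

\bibitem[GLZ14]{GLZ14} G.~Godefroy, G.~Lancien, V.~Zizler, The
non-linear geometry of Banach spaces after Nigel Kalton, {\it Rocky
Mountain J. Math.} {\bf44} (2014), 1529--1583.

\bibitem[HM82]{HM82} S.~Heinrich, P.~Mankiewicz, Applications of
ultrapowers to the uniform and Lipschitz classification of Banach
spaces, {\it Studia Math.} {\bf73} (1982), 225--251.

\bibitem[JL80]{JL80} W.\,B.~Johnson, J.~Lindenstrauss, Examples of
$\mathcal L_1$ spaces, {\it Ark. Mat.} {\bf18} (1980), 101--106.

\bibitem[JLS96]{JLS96} W.\,B.~Johnson, J.~Lindenstrauss,
G.~Schechtman, Banach spaces determined by their uniform structures,
{\it Geom. Funct. Anal.} {\bf6} (1996), 430--470.

\bibitem[Kal04]{Kal04} N.\,J.~Kalton, Spaces of Lipschitz and H\"older
functions and their applications, {\it Collect. Math.} {\bf55} (2004),
171--217.

\bibitem[Kal12]{Kal12} N.\,J.~Kalton, The uniform structure of Banach
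spaces, {\it Math. Ann.} {\bf354} (2012), 1247--1288.

\bibitem[Kal13]{Kal13} N.\,J.~Kalton, Examples of uniformly
homeomorphic Banach spaces, {\it Israel J. Math.} {\bf194} (2013),
151--182.

\bibitem[Lin64]{Lin64} J.~Lindenstrauss, On a certain subspace of
$\ell_1$, {\it Bull. Acad. Polon. Sci. S\'er. Sci. Math. Astronom.
Phys.} {\bf12} (1964), 539--542.

\bibitem[OAI26]{OAI26} OpenAI, Lipschitz equivalent separable Banach
spaces need not be linearly isomorphic, preprint, September 2026,
{\tt github.com/openai/math}.

\bibitem[Ost12]{Ost12} M.\,I.~Ostrovskii, Embeddability of locally
finite metric spaces into Banach spaces is finitely determined, {\it
Proc. Amer. Math. Soc.} {\bf140} (2012), 2721--2730.

\bibitem[Rib84]{Rib84} M.~Ribe, Existence of separable uniformly
homeomorphic nonisomorphic Banach spaces, {\it Israel J. Math.}
{\bf48} (1984), 139--147.

\end{thebibliography}
\end{small}

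\end{document}
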